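\documentclass[10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}\newcommand{\cU}{\mathcal U}\newcommand{\fX}{\mathfrak X}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}\newcommand{\bG}{\mathbf G}\newcommand{\bk}{\mathbf k}
\newcommand{\an}{\mathrm{an}}\newcommand{\Fil}{\mathrm{Fil}}
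\newcommand{\hotimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}

\title[Partially classical families of infinite slope]{Primitive ideals, Fontaine's operator and partially classical families of infinite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the locally analytic vectors in Hecke eigenspaces of $p$-adic automorphic forms on definite unitary groups of any rank, with no finite slope assumption. Fontaine's nilpotent operator and the Hodge filtration attach a Young tableau to a Galois representation. We prove that it is a lower bound for the Robinson--Schensted tableau of any primitive ideal that kills a non-zero vector of the eigenspace. Under the Taylor--Wiles hypothesis and for $p$ unramified, we prove an automorphy lifting theorem for partially de Rham representations. It shows that the bound is attained near every classical point. It also shows that at every classical point, supercuspidal ones included, each primitive ideal with the right infinitesimal character is the annihilator of a subrepresentation whose dimension is half that of the associated nilpotent orbit.
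\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be an odd prime. This paper is about the locally analytic representations that occur in spaces of $p$-adic automorphic forms. For forms of finite slope, Breuil--Hellmann--Schraen \cite{BHS3} and Wu \cite{Wu} related the small subrepresentations, the \emph{partially classical} ones, to degeneracies of Fontaine's nilpotent operator. They use Emerton's Jacquet module, which vanishes unless the Galois representation is trianguline. Our aim is a theory of the same kind in all slopes. We replace highest weight vectors by annihilators in the enveloping algebra.

\subsection{Two tableaux and main results}\label{ss:main}
Let $F/F^+$ be a CM extension in which all places of the set $S_p$ of $p$-adic places of $F^+$ split. Let $\mathbb G$ be a definite unitary group of rank $n\ge2$ over $F^+$ that splits over $F$, and let $U^p$ be a tame level. Take a large finite extension $L$ of $\Q_p$ and let $\Sigma=\coprod_{v\in S_p}\Sigma_v$ be the set of embeddings $F^+\hookrightarrow L$. Put $G_p=\prod_{v\in S_p}\mathrm{GL}_n(F_v^+)$ and $\fg=\prod_{\tau\in\Sigma}\mathfrak{gl}_{n/L}$. We localize the space $\widehat S(U^p,L)$ of $p$-adic automorphic forms at an absolutely irreducible $\overline\rho$, and write $\mathbb T$ for its completed Hecke algebra. A point of $\Spf(\mathbb T)^{\mathrm{rig}}$ gives a Galois representation $\rho$ and an eigenspace $\Pi(\rho)$. For a two-sided ideal $I\subset U(\fg)$, the locally analytic vectors killed by $I$ form a closed $G_p$-subrepresentation $\Pi(\rho)^{\an}[I]$.

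Suppose that for each $\tau$ the $\tau$-Sen weights of $\rho$ are integers $h_{\tau,1}<\dots<h_{\tau,n}$. Fontaine's space $D_{\mathrm{pdR},\tau}(\rho)$ has a Hodge flag, whose step $\Fil_{\tau,k}$ accounts for the $k$ smallest weights. It also has a nilpotent operator $\nu_\tau$ which preserves the flag. By a \emph{tableau} we mean a family $T=(T_\tau)_{\tau\in\Sigma}$ of standard Young tableaux with $n$ boxes. Let $c_T(\tau,j,k)$ be the number of entries $\le k$ in the first $j$ rows of $T_\tau$. By Spaltenstein \cite{Sp} there is a unique tableau $T(\rho)$ such that
\begin{equation}\label{eq:tab}
c_{T(\rho)}(\tau,j,k)=\dim\ker\bigl(\nu_\tau^j\mid\Fil_{\tau,k}\bigr)\qquad\text{for all }\tau,j,k.
\end{equation}
We write $T\le T'$ if $c_T\ge c_{T'}$. The least tableau has one row at each $\tau$, and it equals $T(\rho)$ exactly when $\rho$ is de Rham.

By Joseph's theorem, tableaux also parameterize the primitive ideals $I_T\subset U(\fg)$ with the infinitesimal character given by $h$ (see \S\ref{ss:env}). The associated variety of $I_T$ is the closure of a nilpotent orbit of dimension $2e_T$, where $e_T$ counts the pairs of entries that lie in different rows of the same $T_\tau$. For the least tableau, $\Pi(\rho)^{\an}[I_T]$ is the space of locally algebraic vectors. Our first result compares the two parameterizations.

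\begin{theorem}[Theorem \ref{thm:nec}]\label{thm:A}
If $\Pi(\rho)^{\an}[I_T]\neq0$, then $T(\rho)\le T$.
\end{theorem}

For results in the other direction we use patching, and we make the following assumption.
\begin{itemize}
\item[(H)] The prime $p$ is unramified in $F^+$, and the hypotheses of \cite[\S4.2]{Wu} hold. That is, $F/F^+$ is unramified, $\zeta_p\notin F$, $\mathbb G$ is quasi-split at all finite places, $U^p$ is sufficiently small and hyperspecial at inert places, and $\overline\rho(\mathrm{Gal}(\overline F/F(\zeta_p)))$ is adequate.
\end{itemize}
The \emph{dimension} of an admissible locally analytic representation is its canonical, or Gelfand--Kirillov, dimension \cite[\S8]{ST}.

\begin{theorem}[Theorem \ref{thm:class}]\label{thm:B}
Assume {\rm(H)}. Let $\rho_0$ be classical, i.e.\ $\Pi(\rho_0)$ has non-zero locally algebraic vectors.
\begin{enumerate}
\item For every tableau $T$, the representation $\Pi(\rho_0)^{\an}[I_T]$ has dimension $e_T$ and its annihilator is exactly $I_T$.
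\item There is a neighbourhood of $\rho_0$ in $\Spf(\mathbb T)^{\mathrm{rig}}$ with the following property. For every $\rho$ in it with the same Sen weights as $\rho_0$, the tableau $T(\rho)$ is the least $T$ such that $\Pi(\rho)^{\an}[I_T]\ne0$, and $\Pi(\rho)^{\an}[I_{T(\rho)}]$ has dimension $e_{T(\rho)}$.
\end{enumerate}
\end{theorem}

The inertial types of $\rho_0$ above $p$ are arbitrary. Part (1) is an analogue of the existence of companion constituents which makes sense at supercuspidal points. It implies that $\Pi(\rho_0)^{\an}$ has length at least $t_n^{[F^+:\Q]}$, where $t_n$ is the number of standard tableaux with $n$ boxes. By part (2), the action of the Lie algebra on $\Pi(\rho)^{\an}$ determines the Jordan type of Fontaine's operator on each step of the Hodge filtration.

\begin{example}
Let $n=3$ and fix $\tau$. In a basis adapted to the Hodge flag, $\nu_\tau$ has entries $\nu_{12},\nu_{23},\nu_{13}$. There are four tableaux. The single row corresponds to $\nu_\tau=0$, and the single column to $\nu_{12}\nu_{23}\neq0$. The rows $\{1,2\},\{3\}$ correspond to $\nu_{12}=0$ and $\nu_\tau\ne0$. The rows $\{1,3\},\{2\}$ correspond to $\nu_{12}\neq0$ and $\nu_{23}=0$. Their contributions to $e_T$ are $0,3,2,2$.
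\end{example}

\subsection{Partially classical families}
Theorem \ref{thm:B} follows from a statement in which the weights vary, and may be non-regular or non-integral. A \emph{pattern} $\bk$ divides the $n$ weights at each $\tau$ into blocks and prescribes integral differences inside each block. Each of the $s$ blocks can be translated freely by a parameter $z_b$. The block sizes define a partial flag variety, whose dimension we call $e$. On the automorphic side, $\bk$ gives a family of ideals $I_{\bk,z}\subset U(\fg)$, $z\in\A^s$, which kill generalized Verma modules. On the Galois side, let $\fX$ be the patched deformation space and let $\Pi(x)$ be the representation attached to $x\in\fX$. We define a Zariski closed subset $\fX_\bk\subset\fX\times\A^s$ by asking that Fontaine's operator be as degenerate as it is at de Rham points (Definition \ref{def:locus}). A generic classical point of $\fX_\bk$ lies on one distinguished irreducible component, which we call \emph{automorphic} (Proposition \ref{prop:model}).

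\begin{theorem}[Theorem \ref{thm:lift}]\label{thm:C}
Assume {\rm(H)}. For $(x,z)\in\fX\times\A^s$, we have $\Pi(x)^{\an}[I_{\bk,z}]\ne0$ if and only if $(x,z)$ lies on an automorphic component of $\fX_\bk$. In that case $\Pi(x)^{\an}[I_{\bk,z}]$ has dimension $e$.
\end{theorem}

With one block at each $\tau$, this is the familiar fact that automorphy propagates along the components of potentially semistable deformation spaces. With one block at each $\tau\in J$ and blocks of size one elsewhere, it says that the existence of locally $J$-algebraic vectors propagates along the components of the $J$-de Rham locus. In contrast with potentially semistable components, these components do not keep the inertial type fixed.

\begin{theorem}[Corollary \ref{cor:cris}]\label{thm:D}
Assume {\rm(H)}. Suppose that for each $v\in S_p$ there is $\tau\in\Sigma_v$ whose first block has size one. Then crystalline classical points are Zariski dense in every automorphic component of $\fX_\bk$.
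\end{theorem}

\begin{remark}
We expect the conclusion of Theorem \ref{thm:B}(2) for every $\rho$ with regular integral weights. We do not prove this: we have no method to show that a given component of $\fX_\bk$ contains a classical point. For the least tableau, the expected statement is the classicality of all regular de Rham points of $\Spf(\mathbb T)^{\mathrm{rig}}$.
\end{remark}

\subsection{Earlier work}
In finite slope, Wu \cite{Wu} proved that partial classicality implies partial de Rhamness, using Ding's partial eigenvarieties \cite{Di}. Theorem \ref{thm:A} is an analogue of this without triangulations. Our local model in \S\ref{ss:model} is a simpler relative of those in \cite{BHS3,Wu}. In infinite slope and for $n=2$, Pan \cite{Pan} related Fontaine's operator to locally algebraic vectors by geometric Sen theory. His method was developed by Qiu--Su \cite{QS}, Matsumoto \cite{Ma} and Jiang \cite{Ji}, and it gives classicality theorems in rank two with no condition on components. For unitary Shimura curves, Qiu and Su prove that locally $J$-algebraic vectors force $\rho$ to be $J$-de Rham, and they conjecture the converse.

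When all blocks have size one, Theorem \ref{thm:C} gives the non-vanishing and the dimension of $\Pi(x)$. That a dimension bound leads to non-vanishing was observed by Gee--Newton \cite{GN}. Sharp bounds for $\mathrm{GL}_2$ are due to Breuil--Herzig--Hu--Morra--Schraen \cite{BHHMS} and to Sorgdrager \cite{So}.

\subsection{The method}
Theorem \ref{thm:A} rests on a density statement. Locally algebraic vectors whose weights follow $\bk$ are dense among all vectors killed by the family of ideals $I_{\bk,z}$. So a closed condition satisfied by the former is satisfied by the latter. This refines the argument by which Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS} compute infinitesimal characters.

The difficulty in Theorem \ref{thm:C} is that the family $\Pi(x)^{\an}[I_{\bk,z}]$ is not dual to a coherent sheaf, and has no evident model over the Iwasawa algebra. We work with distribution algebras at radii where the logarithm has two dominant terms. At such a radius, the characteristic variety of a fibre consists of elements $Y\in\fg_{\overline\F_p}$ such that all $Y+t\,\mathrm{Fr}(Y)$ are nilpotent and $Y+\mathrm{Fr}(Y)$ lies in the closure of a nilpotent orbit of dimension $2e$. The idea of extracting several equations from each Casimir element in this way is Sorgdrager's \cite{So}. We carry it out in families and add the equations of $I_{\bk,z}$. We then show that the resulting variety has dimension at most $e$. For this we adapt Ginzburg's proof \cite{Gi} that the global nilpotent cone is isotropic. A dimension count gives non-vanishing on open sets, and an integrality argument at the nodes of semistable curves extends it to whole components.

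\subsection{Outline of the paper}
\S\ref{s:alg} collects the Lie theory that we need. \S\ref{s:loci} defines the loci $\fX_\bk$ and gives their local models. \S\ref{s:dens} contains the density arguments and the proof of Theorem \ref{thm:A}. \S\ref{s:ch} bounds the characteristic varieties. \S\ref{s:lift} proves the lifting theorem and its consequences.

\subsection{Notation}
Let $\cO$, $\varpi$ and $\F$ be the ring of integers, a uniformizer and the residue field of $L$. We freely replace $L$ by a finite extension. Let $\bG=\prod_{\tau}\mathrm{GL}_n$ over $\cO$. Let $\fb\supset\fu$ be the upper triangular and strictly upper triangular matrices in $\fg$. We identify $\fg$ with $\fg^*$ by the trace form and write $U=U(\fg)$. Put $K=\prod_v\mathrm{GL}_n(\cO_{F_v^+})$.

The cyclotomic character has weight $1$. For regular integral weights $h$ as above, $V(h)$ is the algebraic representation of highest weight $(h_{\tau,n+1-i}+i-1)_{\tau,i}$. For any multisets $h_\tau=\{a_{\tau,1},\dots,a_{\tau,n}\}$, we write $\chi_h$ for the infinitesimal character of the highest weight $(a_{\tau,i}+i-1)_{\tau,i}$.

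\section{Nilpotent pencils and enveloping algebras}\label{s:alg}
This section is purely algebraic. Its first part is used for dimension bounds, the second for local models, and the third for both density and dimensions.

\subsection{Nilpotent pencils}
In this subsection $\bG$ and $\fg$ are taken over $\overline\F_p$.

\begin{lemma}\label{lem:pencil}
Let $O_0,O_1,O_\infty$ be nilpotent orbits. Let $W$ be the variety of pairs $(A,B)\in O_0\times O_\infty$ such that $A+B\in O_1$ and $A+tB$ is nilpotent for all $t$. Then
\[\dim W\le\tfrac12(\dim O_0+\dim O_1+\dim O_\infty).\]
\end{lemma}
\begin{proof}
Let $E$ be a field over $\overline\F_p$ with a derivation $\partial$, and let $N\in\fg(E)$ be nilpotent. Choose $g\in\bG(E)$ with $g^{-1}Ng\in\fu(E)$ and put $\theta(N)=\tr(N\,\partial g\,g^{-1})$. This value does not change if $g$ is multiplied on the right by an upper triangular matrix or by a permutation matrix. By the Bruhat decomposition it is independent of $g$. Clearly $\theta(cN)=c\theta(N)$ for $c\in E$.

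Let $(A,B)\in W(E)$ and extend $\partial$ to $E(t)$ by $\partial t=0$. Since the flag variety $\mathcal B$ is proper, a matrix $g$ for $A+tB$ can be chosen regular and invertible at any given closed point of $\mathbb P^1_E$. Hence $\theta(A+tB)$ is regular on $\A^1$, and $t^{-1}\theta(A+tB)=\theta(t^{-1}A+B)$ is regular at $\infty$. Thus $\theta(A+tB)$ is a polynomial of degree at most one in $t$. Evaluating at $0,1,\infty$ gives
\begin{equation}\label{eq:theta}
\theta(A+B)=\theta(A)+\theta(B).
\end{equation}

View $T^*\mathcal B$ as the variety of nilpotent elements with a stable flag. Let $\widetilde W\subset(T^*\mathcal B)^3$ be the set of points whose nilpotent elements are $(A,B,-A-B)$ with $(A,B)\in W$. Take for $E$ the function field of a component of $\widetilde W$. Then (\ref{eq:theta}), for all $\partial$, says that the Liouville form vanishes at the generic point of this component. So the component is isotropic, and $\dim\widetilde W\le3\dim\mathcal B$. The Springer fibre over a point of $O_i$ has dimension $\dim\mathcal B-\frac12\dim O_i$ by \cite{Sp}. The lemma follows.
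\end{proof}

\begin{proposition}\label{prop:pencil}
Let $\mathrm{Fr}$ be the Frobenius of an $\F_p$-structure on $\bG$, and let $O$ be a nilpotent orbit. The variety
\[\cN_O=\{Y\in\fg\mid Y+t\,\mathrm{Fr}(Y)\text{ is nilpotent for all }t,\ \ Y+\mathrm{Fr}(Y)\in\overline O\}\]
has dimension at most $\frac12\dim O$.
\end{proposition}
\begin{proof}
Fix the orbit $O_0$ of $Y$ and the orbit $O_1\subset\overline O$ of $Y+\mathrm{Fr}(Y)$. Put $O_\infty=\mathrm{Fr}(O_0)$, which has the same dimension as $O_0$. The variety of pairs $(Y,g)\in O_0\times\bG$ with $(Y,\Ad(g)\mathrm{Fr}(Y))\in W$ has dimension $\dim W+\dim\bG-\dim O_\infty$. By Lang's theorem every $g$ is of the form $h^{-1}\mathrm{Fr}(h)$, and then $\Ad(h)$ identifies the fibre over $g$ with the fibre over $1$. So the fibre over $1$ has dimension $\dim W-\dim O_\infty$. This is at most $\frac12\dim O_1$ by Lemma \ref{lem:pencil}.
\end{proof}

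\subsection{Cones in the Borel subalgebra}\label{ss:cones}
We return to characteristic $0$. Let $\pi$ consist of a partition of $\{1,\dots,n\}$ into blocks for each $\tau$. Let $s$ be the total number of blocks, and let $e$ be the total number of pairs $i<j$ in different blocks. Write $\fz_\pi$ for the diagonal matrices that are constant on blocks. Let $C_\pi\subset\fb$ be the closure of the set of conjugates of $\fz_\pi$ under upper unipotent matrices. It is an irreducible cone of dimension $s+e$.

Suppose that $\nu\in\fb$ has its diagonal in $\fz_\pi$, with distinct values on distinct blocks at each $\tau$. Then $\nu\in C_\pi$ if and only if $\nu$ is diagonalizable. For $\nu\in\fu$, formula (\ref{eq:tab}) with the standard flag defines a tableau $T(\nu)$, and every tableau occurs \cite{Sp}. We write $C_T$ for $C_\pi$ when $\pi$ is given by the rows of $T$.

\begin{lemma}\label{lem:cone}
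If $\nu\in\fu$ and $T(\nu)=T$, then $\nu\in C_T$.
\end{lemma}
\begin{proof}
We treat one $\tau$, over an algebraically closed field $E$, by induction on $n$. Write $\nu=\left(\begin{smallmatrix}\nu'&v\\0&0\end{smallmatrix}\right)$, and suppose that $n$ lies in row $b$. Then $\ker\nu^b$ is larger than $\ker\nu'^{\,b}$, so $v\in\im\nu'+\ker\nu'^{\,b-1}$.

By induction, $\nu'$ lifts to an upper triangular $\widetilde\nu'$ over $E[[\epsilon]]$ that is diagonalizable over $E((\epsilon))$, with distinct diagonal entries $\epsilon_c\in\epsilon E[[\epsilon]]$ on the rows $c$. If row $b$ contains only $n$, choose a further distinct element $\epsilon_b$. Let $W$ be the reduction of the saturation of $\im(\widetilde\nu'-\epsilon_b)$. It contains $\im\nu'$. It also contains the reduction of $\ker\prod_{c<b}(\widetilde\nu'-\epsilon_c)$. That reduction lies in $\ker\nu'^{\,b-1}$ and has the same dimension, by (\ref{eq:tab}). Hence $v\in W$. Lift $v$ to an element $\widetilde v$ of the saturation. Then $\left(\begin{smallmatrix}\widetilde\nu'&\widetilde v\\0&\epsilon_b\end{smallmatrix}\right)$ is generically diagonalizable and lifts $\nu$.
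\end{proof}

\subsection{Patterns and ideals}\label{ss:env}
A \emph{pattern} $\bk$ consists, for each $\tau$, of an ordered list of non-empty finite sets $k_b\subset\Z$ whose sizes add up to $n$. We call the indices $b$ blocks, and let $s$ be their total number. Let $Q\subset\bG$ be the standard parabolic subgroup with these block sizes, and put $e=\dim\bG/Q$.

For $z=(z_b)\in\A^s$, let $h(z)_\tau$ be the multiset $\coprod_b(z_b+k_b)$, where $b$ runs over the blocks at $\tau$. List its elements as $a_1,\dots,a_n$, block after block, with each $k_b$ in decreasing order. Let $M(z)$ be the generalized Verma module for $Q$ of highest weight $(a_i+i-1)_i$. It is induced from the twist by $z$ of a fixed algebraic representation $V_0$ of the Levi subgroup. We call $z$ \emph{dominant} if $z\in\Z^s$ and the lists are strictly decreasing. In that case the simple quotient of $M(z)$ is $V(z):=V(h(z))$. The dominant $z$ with gaps larger than any given bound between consecutive blocks are dense in $\Z_p^s$.

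Define a two-sided ideal of $U[z]$ by
\[I_\bk=\{u\in U[z]\mid u(z)\text{ kills }V(z)\text{ for every dominant }z\},\]
and let $I_{\bk,z}$ be its specialization at a point $z$. It contains $\ker\chi_{h(z)}$. It also kills $M(z)$. Indeed, the action on $M(z)$ is polynomial in $z$, and $M(z)\to V(z)$ is injective in any fixed range of degrees once the gaps are large.

Fix regular integral weights $h$. A tableau $T$ defines a pattern $\bk_T$: its blocks are the rows of $T_\tau$ from top to bottom, and $k_b=\{h_{\tau,i}\mid i\text{ in row }b\}$. Thus $h(0)=h$ and $e=e_T$. Let $I_T$ be the annihilator of the simple quotient of $M(0)$, so that $I_{\bk_T,0}\subset I_T$. The list $a_1,\dots,a_n$ is the reversed row word of $T_\tau$, and reversal preserves Knuth equivalence. So Joseph's classification \cite{Jo} takes the following form (see \cite{Ja} for all the facts in this paragraph). \emph{The map $T\mapsto I_T$ is a bijection onto the primitive ideals containing $\ker\chi_h$, and $U/I_T$ has Gelfand--Kirillov dimension $2e_T$.} In particular, $I_T\subsetneq I_{T'}$ implies $e_{T'}<e_T$. Moreover, $U/(\ker\chi_h)$ has finite length as a bimodule, its prime ideals are primitive, and its unique maximal ideal is the annihilator of $V(h)$.

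We need integral information on $I_\bk$. For $0\ne c\in\varpi\cO$, let $\cU_c=U(c\fg_\cO)[cz]\subset U[z]$, and let $\widehat\cU_c$ be its $\varpi$-adic completion. The ring $\cU_c/\varpi$ is the coordinate ring of $\fg^*_\F\times\A^s_\F$. A module is called \emph{pure of dimension $d$} if all its non-zero submodules have dimension $d$.

\begin{lemma}\label{lem:env}
\begin{enumerate}
\item $U[z]/I_\bk$ is a finite $U$-module, pure of Gelfand--Kirillov dimension $2e+s$.
\item The support of $\cU_c/(I_\bk\cap\cU_c,\varpi,cz)$ in $\fg^*_\F$ lies in the closure of the Richardson orbit $O$ of $Q$, which has dimension $2e$.
\item If $u\in\widehat\cU_c[1/p]$ kills $V(z)$ for all dominant $z$, then $u\in I_\bk\widehat\cU_c[1/p]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use twisted differential operators, as in \cite{BB,AW}. Let $X$ be the flag variety over $\cO$ of the parabolic opposite to $Q$. A lattice in $V_0$ gives a vector bundle on $X$, whose twist by a dominant $z$ has $V(z)$ as its space of sections over $L$. Let $\cD$ be the sheaf of differential operators on this bundle, without divided powers and with the universal twist $z$. On the big cell it is $\mathrm{End}(V_0)\otimes\cO[x,\partial,z]$. Give $\partial$ and $z$ degree one. Put $\cD_c=\sum_jc^j\cD_{\le j}$ and $B=\Gamma(X,\cD_c)$.

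There is a filtered map $\cU_c\to B$. The sheaf $\mathrm{gr}\,\cD_c$ comes from a vector bundle on $\bG\times^Q(\fz+\mathfrak n)$, where $\fz$ is the centre of the Levi subalgebra and $\mathfrak n$ is the nilradical. On it $\mathrm{gr}\,\cU_c$ acts through the proper morphism
\[\phi:\bG\times^Q(\fz+\mathfrak n)\longrightarrow\fg^*\times\A^s.\]
Hence $B$ is a finite $\cU_c$-module on either side.

Since $X_\F$ is integral, $B/\varpi$ injects into the sections of $\cD_c/\varpi$ on the big cell. So an element of the completion $\widehat B$ is determined by its expansion as a convergent series in $x,c\partial,cz$. Suppose that it kills all $V(z)$. A given $V_0$-valued polynomial $P(x)$ lies in $V(z)$ when the gaps are large. So the image of $P$, a convergent series in $x$ and $cz$, vanishes for $z$ in a dense subset of $\Z_p^s$, and is therefore zero. As this holds for all $P$, the element is zero.

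It follows that $I_\bk\cap\cU_c$ is the kernel of $\cU_c\to B$. Completion is exact on finite $\cU_c$-modules, so we get (3). By the Artin--Rees lemma, $\cU_c/(I_\bk\cap\cU_c,\varpi)$ is a subquotient of some $B/\varpi^j$. It is thus supported on the image of $\phi_\F$, and setting $cz=0$ gives (2). Finally, $\mathrm{gr}\,B[1/p]$ is torsion free over the image of $\phi_L$. This image is irreducible of dimension $2e+s$ and is finite over $\fg^*$, which gives (1).
\end{proof}

\section{Partially de Rham loci}\label{s:loci}
We recall the global objects, define the loci $\fX_\bk$, and describe them near de Rham points.

\subsection{The global settings}\label{ss:global}
We consider a complete local Noetherian algebra $R$ over $\cO[[t_1,\dots,t_q]]$ and a right $R[[K]]$-module $M$ in one of two cases.
\begin{itemize}
\item The \emph{unpatched} case: $q=0$, $R=\mathbb T$, and $M$ is the dual of the unit ball of the localization of $\widehat S(U^p,L)$.
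\item The \emph{patched} case, under (H): $R=R_\infty$ and $M=M_\infty$ as in \cite{CEG} and \cite[Thm.~3.5]{BHS1}. Here $R_\infty$ is a power series ring over the completed tensor product of the reduced, $p$-torsion free framed deformation rings at a finite set $S\supset S_p$ of split places.
\end{itemize}
Put $\fX=\Spf(R)^{\mathrm{rig}}$. For $x\in\fX$, let $\Pi(x)$ be the eigenspace of $x$ in $\Hom^{\mathrm{cont}}(M,L)$. Under (H), $\mathbb T$ is a quotient of $R_\infty$, and the two definitions of $\Pi(x)$ agree at the points of $\mathbb T$ (see the end of \cite[\S4.4]{Wu}). In both cases the following hold.
\begin{itemize}
\item[(M1)] $M$ is finite free over $\cO[[t_1,\dots,t_q]][[H]]$ for some uniform open normal subgroup $H\subset K$.
\item[(M2)] For regular integral $h$ and open $H'\subset K$, the ring $R[1/p]$ acts on $M\otimes_{\cO[[H']]}V(h)$ through a reduced quotient. The points of this quotient are de Rham of weights $h$, and they are crystalline if $H'=K$.
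\end{itemize}
The points that occur in (M2) are the \emph{classical} points. In the unpatched case (M2) is local-global compatibility for classical forms. In the patched case it follows by patching the forms of level $H'$ and weight $h$, as in \cite[Lem.~4.17]{CEG}. The action factors through the reduced union of finitely many potentially semistable quotients of $R_\infty$.

In the patched case, call $y\in\fX$ \emph{generic} if it is de Rham with regular weights and, for each $v\in S$, its Weil--Deligne representation at $v$ has no non-zero map to its Tate twist. We also use the following facts (\cite[Lem.~4.18]{CEG}, \cite[Thm.~3.5]{BHS1}, \cite[Thm.~3.3.4]{Ki}, \cite[\S\S1--2]{Al}).
\begin{itemize}
\item[(M3)] $M$ is projective over $\cO[[t_1,\dots,t_q]][[K]]$, and $\fX$ is equidimensional of dimension $q+\dim\fb$. Generic points are Zariski dense in each of the supports in (M2). Classical points of $\mathbb T$ are generic.
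\end{itemize}

\subsection{The loci}
Let $\Sp A\subset\fX$ be an affinoid and let $\tau\in\Sigma_v$. For $m$ large, the local Galois representation at $v$ has a module $D^+_{\mathrm{dif}}$ over $(A\otimes F_v^+(\mu_{p^m}))[[t]]$, whose formation commutes with base change (\cite{BC}, \cite[App.~A]{Wu}). Enlarge $L$ and extend $\tau$ to $F_v^+(\mu_{p^m})$. We get a projective $A[[t]]$-module $D_\tau$ of rank $n$. It has an $A$-linear connection $\nabla$ with $\nabla t=t(\nabla+1)$, which lifts the Sen operator. The cyclotomic Galois group permutes the extensions of $\tau$ and commutes with $\nabla$, so what follows does not depend on the choices.

Suppose that the Sen weights of $x$ are integers. Let $a\in\Z$ and let $N$ be large. The generalized $a$-eigenspace of $\nabla$ on $D_{\tau,x}/t^N$ is identified with the step of the Hodge filtration of $D_{\mathrm{pdR},\tau}$ that accounts for the weights $\le a$. Under this identification $\nabla-a$ is Fontaine's operator $\nu_\tau$. The same holds for Artinian deformations of $x$. (See \cite[\S3]{Fo}, \cite[\S3.2]{BHS3} and \cite[App.~A]{Wu}.)

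\begin{definition}\label{def:locus}
Let $\fX_\bk$ be the set of $(x,z)\in\fX\times\A^s$ that satisfy the following conditions.
\begin{itemize}
\item[(a)] The Sen weights of $x$ are $h(z)$.
\item[(b)] Let $J$ be a set of blocks at some $\tau$, let $m_b\in\Z$ for $b\in J$, and let $N\geq 1$ be larger than all $m_b-\min k_b$. Then
\[\dim\ker\Bigl(\prod_{b\in J}(\nabla-z_b-m_b)\Bigm|D_{\tau,x}/t^N\Bigr)\ge\sum_{b\in J}\#\{k\in k_b\mid k\le m_b\}.\]
\end{itemize}
\end{definition}
Condition (b) is the vanishing of certain minors. So $\fX_\bk$ is Zariski closed, and we give it the reduced structure. By (a) it is finite over $\fX$.

\begin{lemma}\label{lem:locus}
\begin{enumerate}
\item If $z\in\Z^s$ and $x$ is de Rham of weights $h(z)$, then $(x,z)\in\fX_\bk$.
\item If $(x,0)\in\fX_{\bk_T}$, then $T(x)\le T$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $\nabla$ is semisimple on $D_{\tau,x}/t^N$. The multiplicity of an eigenvalue $a$ is the number of weights in $(a-N,a]$, and (b) follows. For (2), apply (b) to the first $j$ rows of $T_\tau$, with all $m_b=h_{\tau,k}$ and $N$ large.
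\end{proof}

\subsection{Local models}\label{ss:model}
In this subsection we are in the patched case. Call an irreducible component of $\fX_\bk$ \emph{horizontal} if $z_b-z_{b'}$ is non-constant on it for all distinct blocks $b,b'$ at the same $\tau$.

Let $y$ be a generic point of weights $h$, which we may take to be $L$-rational. Choose bases of $D_{\mathrm{pdR},\tau}$ over $\widehat\cO_{\fX,y}$ adapted to the Hodge flags. Fontaine's operator then gives a morphism $\nu:\Spec\widehat\cO_{\fX,y}\to\fb$ that sends $y$ to $0$. The Sen weights over $\widehat\cO_{\fX,y}$ are $h_{\tau,i}+(\nu_\tau)_{ii}$. Suppose that $h=h(z)$. The blocks of $\bk$ divide up the weights of $y$, so they define partitions $\pi$ as in \S\ref{ss:cones}.

\begin{proposition}\label{prop:model}
The morphism $\nu$ is formally smooth. Exactly one horizontal component $C$ of $\fX_\bk$ passes through $(y,z)$. Its completion there is $\nu^{-1}(C_\pi)$, and $\dim C=q+s+e$.
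\end{proposition}
\begin{proof}
Let $r_v$ be the local representations at $y$. Genericity gives $H^2(F_v^+,\mathrm{ad}\,r_v)=0$ for $v\in S$, so $\fX$ is smooth at $y$. For $v\in S_p$ it also gives $H^1_g=H^1_f$. By the formula of Bloch--Kato, $H^1_g$ then has codimension $[F_v^+:\Q_p]n(n+1)/2$ in $H^1(F_v^+,\mathrm{ad}\,r_v)$. The kernel of $d\nu$ consists of the de Rham deformations, so it has codimension $\dim\fb$. Thus $\nu$ is formally smooth.

The weights of $y$ are distinct. So on the completion at $(y,z)$, condition (a) says that $(\nu_\tau)_{ii}$ equals the variation $\epsilon_b$ of $z_b$ for all $i$ in block $b$. Consider a prime of this completion at which the $\epsilon_b$ are distinct for each $\tau$. If $\nu$ is diagonalizable at that prime, so is $\nabla$ on $D_\tau/t^N$, and (b) holds. Conversely, (b) for $J=\{b\}$ and large $m_b,N$ says that $\ker(\nu_\tau-\epsilon_b)$ has dimension $|k_b|$. So $\nu$ is diagonalizable. Hence the completion of $\fX_\bk$ agrees with $\nu^{-1}(C_\pi)$ outside the hyperplanes $\epsilon_b=\epsilon_{b'}$.

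The completion of an irreducible cone at its vertex is integral. So $\nu^{-1}(C_\pi)$ is integral, of dimension $\dim\fX-\dim\fb+s+e=q+s+e$. No branch of a horizontal component lies in one of the hyperplanes, while every other component through $(y,z)$ does. This proves the proposition.
\end{proof}

We call $C$ an \emph{automorphic component} if it arises in this way from a generic classical point $y$.

\begin{lemma}\label{lem:strata}
Let $y$ be generic of weights $h$, and let $C$ be the horizontal component of $\fX_{\bk_T}$ through $(y,0)$. There is a neighbourhood of $y$ in which every $x$ of weights $h$ with $T(x)=T$ satisfies $(x,0)\in C$. Moreover, there is a smooth connected affinoid curve mapping to this neighbourhood, whose image contains $y$, and all but finitely many of whose points map to such $x$.
\end{lemma}
\begin{proof}
Among points of weights $h$, the condition $T(x)\le T'$ is given by the vanishing of minors. It defines a closed subspace $Z_{T'}$, whose completion at $y$ has underlying set $\nu^{-1}\{\nu\in\fu\mid T(\nu)\le T'\}$. Consider the components of $Z_T$ through $y$ that lie in no $Z_{T'}$ with $T'<T$. There is at least one, since $\{\nu\mid T(\nu)=T\}$ is a non-empty cone. The generic point of each of their branches at $y$ has tableau $T$. By Lemma \ref{lem:cone} and Proposition \ref{prop:model}, these components lie in $C$. This gives the first assertion. For the second, take the normalization of a small curve through $y$ in one of these components that lies in no smaller $Z_{T'}$.
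\end{proof}

\section{Partial classicality implies partial de Rhamness}\label{s:dens}
We interpolate the duals of the representations $\Pi(x)^{\an}[I_{\bk,z}]$, and we bound their support using classical points. Both cases of \S\ref{ss:global} are allowed.

\subsection{The modules}
Extend $t_1,\dots,t_q$ to a surjection $\cO[[t_1,\dots,t_a]]\to R$, and put $\Lambda=\cO[[t_1,\dots,t_a]][[H]]$. Let $\mathbb D$ be the open unit polydisc with coordinates $t_1,\dots,t_a$, so that $\fX\subset\mathbb D$. Let $D(H)$ be the algebra of locally analytic distributions. Let $D_r$, for $r\in p^\Q\cap(p^{-1},1)$, be its Banach completions \cite[\S4]{ST}.

Given an affinoid $\Sp A\to\mathbb D\times\A^s$, put $A_r=A\hotimes D_r$. This is a Noetherian Banach algebra, and it receives maps from $\Lambda$ and from $U[z]$. Let $I\subset U[z]$ be a two-sided ideal. Then $IA_r$ is closed and stable under conjugation by $H$, so it is a two-sided ideal. Define
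\[M_{A,r}=M\otimes_\Lambda A_r,\qquad N^I_{A,r}=M_{A,r}/M_{A,r}IA_r,\qquad N_{A,r}=N^{I_\bk}_{A,r}.\]
These are finite $A_r$-modules, and their formation commutes with base change in $A$. By \cite[Thm.~7.1]{ST}, the fibres of the $N^I_{A,r}$ at a point $(x,z)$ form the coadmissible module dual to $\Pi(x)^{\an}[I_z]$. Here $I_z$ is the specialization of $I$, and scalars are extended to the residue field of $(x,z)$.

By (M1), each $t_i$ acts on $M$ by a matrix over $\cO[[t_1,\dots,t_q]][[H]]$ that is nilpotent modulo the maximal ideal. On a closed polydisc in the variables $t_1,\dots,t_q$ and at a fixed $r$, this matrix has spectral radius less than $1$. Therefore any $f\in\cO(\mathbb D)[z]$ acts on every $M_{A,r}$ through one fixed matrix. Its entries are convergent power series in $t_1,\dots,t_q$ with coefficients in $D(H)[z]$. We call these elements of $D(H)[z]$ the \emph{coefficients of $f$}.

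\subsection{Density of classical points}
Let $Y_\bk\subset\fX\times\A^s$ be the Zariski closure of the set of pairs $(y,z)$ with $z$ dominant and $y$ classical of weights $h(z)$. By Lemma \ref{lem:locus}(1), $Y_\bk\subset\fX_\bk$.

\begin{proposition}\label{prop:capture}
The ideal of $Y_\bk$ kills every $N_{A,r}$.
\end{proposition}
\begin{proof}
Since $Y_\bk$ is finite over the quasi-Stein space $\mathbb D$, its ideal is generated by elements $f\in\cO(\mathbb D)[z]$. Put $H_j=H^{p^j}$. By (M2), such an $f$ kills the coherent sheaf attached to $M\otimes_{\cO[[H_j]]}V(z)$, for every $j$ and every dominant $z$. So each coefficient $u$ of $f$ kills all the representations $V(z)\otimes L[H/H_j]$. It is enough to deduce that $u\in I_\bk A_r$.

Choose $c$ so small that $\cU_c\to A_r$ extends continuously to $\widehat\cU_c$. For $j$ large, $g\mapsto\exp(\log g)$ is a locally analytic homomorphism $H_j\to\widehat\cU_c^\times$. It induces a map $D(H_j)\to\widehat\cU_c[1/p]$. For $j$ large, this map is compatible with the maps to $A_r$ and with the actions on all $V(z)$, as one checks on Dirac distributions. Write $u=\sum_{g\in H/H_j}\delta_gu_g$ with $u_g\in D(H_j)[z]$. Applying $u$ to $V(z)\otimes[1]$ shows that each $u_g$ kills each $V(z)$. By Lemma \ref{lem:env}(3), the image of $u_g$ in $A_r$ lies in $I_\bk A_r$.
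\end{proof}

\begin{theorem}\label{thm:nec}
If $\Pi(x)^{\an}[I_{\bk,z}]\ne0$, then $(x,z)\in Y_\bk\subset\fX_\bk$. In particular, if $x$ has regular integral weights and $\Pi(x)^{\an}[I_{\bk_T,0}]\neq0$, then $T(x)\le T$. This applies when $\Pi(x)^{\an}[I_T]\neq0$.
\end{theorem}
\begin{proof}
Combine Proposition \ref{prop:capture} with Lemma \ref{lem:locus}.
\end{proof}

\begin{remark}\label{rem:inf}
Let $\zeta$ lie in the centre of $U$. Its value under the infinitesimal character given by the Sen weights is an analytic function on $\fX$. Lift this function to $f_\zeta\in\cO(\mathbb D)$. The coefficients of $\zeta-f_\zeta$ kill all locally algebraic functions on $H$, so they vanish. Hence $\zeta$ acts on $M_{A,r}$ as $f_\zeta$. This is the theorem of \cite{DPS} on infinitesimal characters in families.
\end{remark}

We now show that a single inertial type is often enough.

\begin{proposition}\label{prop:cris}
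In the patched case, suppose that for each $v\in S_p$ there is $\tau_v\in\Sigma_v$ whose first block has size one. Then the points $(y,z)$ with $y$ classical and crystalline are Zariski dense in $Y_\bk$.
\end{proposition}
\begin{proof}
Let $f\in\cO(\mathbb D)[z]$ vanish at these points. By (M3), $M$ is a direct summand of a free module over $\cO[[t_1,\dots,t_q]][[K]]$, so we may take the coefficients of $f$ in $D(K)[z]$. By (M2) for $H'=K$, they lie in the two-sided ideal $\mathcal I$ of elements that kill all $V(z)$. Fix $u\in\mathcal I$ and a dominant $z$. It suffices to show that $u(z)$ kills the product of any matrix coefficient of $V(z)$ with any locally constant function. For then $f$ vanishes at all the points that define $Y_\bk$.

Over a finite extension of $L$, choose $\xi,\eta\in\bG$ such that, for each $v$, the $n^2$ products $(\xi_{\tau_v})_{1i}(\eta_{\tau_v})_{j1}$ are linearly independent over $L$. Let $\varphi_v(g)$ be the $(1,1)$-entry of $\xi g\eta$ at $\tau_v$. Then $\varphi=(\varphi_v)_v$ is injective on $K$. Let $\Delta(g)$ be the value at $\xi g\eta$ of the highest weight matrix coefficient of $V(z)$, a product of powers of leading minors. For $j=(j_v)\ge0$, let $z+j$ be obtained by adding $j_v$ to the first coordinate at $\tau_v$. It is dominant, and $\Delta\varphi^j$ is a matrix coefficient of $V(z+j)$.

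Write $u(z+j)=\sum_ij^iu_i$, a finite sum over multi-indices $i$. Put $\vartheta_v=X_v\,\partial/\partial X_v$. Then
\[\sum_iu_i\bigl(\Delta\cdot(\vartheta^i\Phi)(\varphi)\bigr)=0\]
for every polynomial $\Phi$ in the $X_v$. A finite union of closed discs in $\A^1$ is a Weierstrass domain. So any locally constant function on $\varphi(K)$ is a limit of polynomials on an affinoid neighbourhood of $\varphi(K)$. Passing to the limit, we get $u(z)(\Delta\psi)=0$ for every locally constant $\psi$ on $K$. The same is true for all two-sided translates of $\Delta$, since $\mathcal I$ is a two-sided ideal. These translates span the matrix coefficients of $V(z)$.
\end{proof}

\section{Characteristic varieties}\label{s:ch}
From now on we assume (H) and work in the patched case. We bound the fibres of $N_{A,r}$ from above and compute its total dimension.

\subsection{Dimension theory}
We take $H=\prod_v(1+pM_n(\cO_{F_v^+}))$, with an ordered basis $g_1,\dots,g_d$. Since $p$ is unramified, the elements $\log g_i$ form a basis of $p\fg_\cO$. We only use the radii
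\[r=p^{-1/(p^m(p-1))},\qquad m\ge1,\]
and ``$r$ large'' means that $m$ is large. Given $m$, we enlarge $L$ so that it contains an element $\alpha$ with $\alpha^{p^m(p-1)}=p$. The unit ball $D_r^\circ$ is $\varpi$-adically complete. Its reduction is the commutative ring $\F[X_1,\dots,X_d]$, where $X_i$ is the class of $(g_i-1)/\alpha$ \cite[\S4]{ST}. We identify its spectrum with $\fg^*_\F$. Let $\mathrm{Fr}$ be the map that raises the $X_i$ to the $p$-th power. It is the Frobenius of the $\F_p$-structure on $\bG$ whose group of points is $K/H$.

Let $A$ be a reduced affinoid algebra with a flat formal model $A^\circ$, and put $\overline A=A^\circ/\varpi$. A finite $A_r$-module $N$ has a finitely generated $A^\circ\hotimes D_r^\circ$-lattice $N^\circ$. Let $\Ch(N)\subset\Spec\overline A\times\fg^*_\F$ be the support of $N^\circ/\varpi$, and let $\dim N$ be its dimension. We use the following standard facts (\cite[\S3]{AW}, \cite[\S8]{ST}, \cite{Bj}).
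\begin{itemize}
\item $\Ch(N)$ and the multiplicities along its components do not depend on the lattice, and they are additive in exact sequences. The dimension does not depend on $A^\circ$.
\item If $A$ is a Tate algebra, then $A_r$ is Auslander regular, and the grade of $N$ is $\dim A+d-\dim N$. The algebra $U$ has the same properties for the Gelfand--Kirillov dimension.
\item Over these rings, $N$ is pure of grade $j$ if and only if $\Ext^i(\Ext^i(N,-),-)$, with coefficients in the ring, vanishes for $i\ne j$. Hence flat base change preserves this property.
\item The dimension of an admissible locally analytic representation is the dimension of its dual at radius $r$, for $r$ large. The latter is non-decreasing in $r$.
\end{itemize}

Put $c=p^{m+1}/\alpha^{p^m}$. It tends to $0$ as $m$ grows. In the series for $\log g_i$, the terms of largest norm are those of degrees $p^m$ and $p^{m+1}$. So $p^{-1}c\log g_i$ lies in $D_r^\circ$ and reduces to $X_i^{p^m}+X_i^{p^{m+1}}$. Thus $U(c\fg_\cO)$ maps to $D_r^\circ$, and on reductions this map induces the morphism
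\begin{equation}\label{eq:log}
\ell:\fg^*_\F\to\fg^*_\F,\qquad X\mapsto\mathrm{Fr}^m(X)+\mathrm{Fr}^{m+1}(X).
\end{equation}
The morphism $\ell$ is finite and flat. By \cite[Prop.~1.2]{ST} and the flatness of completions, $A_r$ is flat over $U$ for every Tate algebra $A$.

\subsection{The fibres}
\begin{proposition}\label{prop:ch}
Let $\Sp A\subset\mathbb D\times\A^s$ be a closed polydisc. For $r$ large, there is a closed subset $\cN\subset\fg^*_\F$ of dimension at most $e$ such that $\Ch(N_{A,r})\subset\Spec\overline A\times\cN$.
\end{proposition}
\begin{proof}
Let $A^\circ$ be the unit ball of $A$. We first show that $\Ch(M_{A,r})$ is a cone in the variables $X$ when $r$ is large (compare \cite{So}). In this paragraph $L$ and $\varpi$ are taken before adjoining $\alpha$. Let $M_1$ be the quotient of $M\otimes_\Lambda A^\circ[[H]]$ by its $\varpi$-torsion. Filter $M_1/\varpi$ by the powers of the augmentation ideal. Its graded module $\mathrm{gr}(M_1/\varpi)$ is finite over $\overline A[X]$. Choose an exact sequence
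\[G_2\to G_1\to G_0\to\mathrm{gr}(M_1/\varpi)\to0\]
with the $G_i$ finite graded free. By completeness it lifts to a filtered exact sequence for $M_1/\varpi$. Since $M_1$ is $\varpi$-torsion free, it lifts further to a complex $P_2\to P_1\to P_0$ of free $A^\circ[[H]]$-modules with cokernel $M_1$.

Each matrix entry of $P_\bullet$ has a prescribed degree $j$. It is the sum of a form of degree $j$ in the $g_i-1$, of terms of higher degree, and of a multiple of $\varpi$. Take $m$ so large that $|\varpi|<r^j$ for all these $j$. Now adjoin $\alpha$, and rescale the basis vectors by the powers of $\alpha$ given by their degrees. We obtain a complex over $A^\circ\hotimes D_r^\circ$ whose reduction is $G_\bullet$. As $G_\bullet$ is exact at $G_1$, the cokernel of this complex is torsion free. It is thus a lattice in $M_{A,r}$ with reduction $\mathrm{gr}(M_1/\varpi)$. So $\Ch(M_{A,r})$ is a cone.

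Let $P$ be a coefficient, of degree $j>0$, of the characteristic polynomial on one factor of $\fg^*$. Let $\zeta\in U$ be a central element with symbol $P$. By Remark \ref{rem:inf}, $c^j(\zeta-f_\zeta)$ kills $M_{A,r}$. The function $f_\zeta$ is bounded on $\Sp A$. So for $m$ large this element is integral and reduces to $P\circ\ell$. Hence $\ell(X)$ is nilpotent for all $X$ that occur in $\Ch(M_{A,r})$. Put $Y=\mathrm{Fr}^m(X)$. Scaling $X$ shows that $Y+t\,\mathrm{Fr}(Y)$ is nilpotent for all $t$.

Finally, for $m$ large $\cU_c$ maps to $A^\circ\hotimes D_r^\circ$, and $cz$ reduces to $0$. By Lemma \ref{lem:env}(2), $\ell(X)\in\overline O$ for all $X$ that occur in $\Ch(N_{A,r})$. We may therefore take $\cN=\mathrm{Fr}^{-m}(\cN_O)$ and apply Proposition \ref{prop:pencil}.
\end{proof}

The conclusion passes to quotients, and to base changes along affinoids mapping to $\Sp A$. In particular
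\begin{equation}\label{eq:upper}
\dim\Pi(x)^{\an}[I_{\bk,z}]\le e\qquad\text{for all }(x,z).
\end{equation}

\subsection{The total dimension}
\begin{proposition}\label{prop:pure}
Let $\Sp A\subset\mathbb D\times\A^s$ be a closed polydisc, with any centre. Then $N_{A,r}$ is zero or has dimension $q+s+2e$.
\end{proposition}
\begin{proof}
Let $\Sp A'$ be a closed polydisc in the variables $t_1,\dots,t_q$ that contains the projection of $\Sp A$. Put
\[N'=\bigl(M\otimes_{\cO[[t_1,\dots,t_q]][[H]]}A'_r[z]\bigr)\big/I_\bk.\]
By (M1), this is a finite direct sum of copies of $(U[z]/I_\bk)\otimes_UA'_r$. By Lemma \ref{lem:env}(1) and flatness, it is a finite $A'_r$-module, pure of dimension $q+s+2e$.

The remaining $t_i$ and the $z_b$ act on $N'$ by continuous endomorphisms, the $t_i$ with spectral radius less than $1$. Choose a closed polydisc $\Sp A''\subset\mathbb D\times\A^s$ over $\Sp A'$ which contains $\Sp A$, and whose other radii exceed these spectral radii. Then $N_{A'',r}=N'$. A submodule of it has the same dimension over $A''_r$ as over $A'_r$, because one lattice computes both. So $N_{A'',r}$ is pure over $A''_r$, of dimension $q+s+2e$.

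The unit ball of $A_r$ is the $\varpi$-adic completion of the Noetherian ring obtained by adjoining the normalized coordinates of $\Sp A$ to the unit ball of $A''_r$. So $A_r$ is flat over $A''_r$, and $N_{A,r}$ is pure of the same grade.
\end{proof}

\section{The lifting theorem}\label{s:lift}
The two propositions of \S\ref{s:ch} force the support of $N$ to have dimension at least $q+s+e$, which is the dimension of an automorphic component. We now pass from this to a statement about every fibre.

\subsection{Constancy of fibres}
Fix $r$ and a closed subset $\cN\subset\fg_\F^*$ of dimension at most $e$, with geometrically irreducible components. In this subsection $N$ is a finite $A_r$-module with $\Ch(N)\subset\Spec\overline A\times\cN$.

For a finite $D_r$-module $P$ with $\Ch(P)\subset\cN$, let $\mu(P)$ be the sum of its multiplicities along the $e$-dimensional components $V$ of $\cN$. Thus $\mu(P)>0$ if and only if $\dim P=e$. For a component $\Gamma$ of $\Spec\overline A$, let $\mu_\Gamma(N)$ be the sum of the multiplicities of $N$ along the $\Gamma\times V$. Suppose that $\overline A$ is equidimensional of dimension $\delta$, and that $f=(f_1,\dots,f_\delta)$ are elements of $A^\circ$ with $\overline A/(f)$ finite. Then Koszul homology satisfies
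\begin{equation}\label{eq:euler}
\sum_i(-1)^i\mu\bigl(H_i(f;N)\bigr)=\sum_\Gamma\mu_\Gamma(N)\sum_i(-1)^i\dim_\F H_i(f;\cO_\Gamma).
\end{equation}
To see this, take a lattice $N^\circ$. Each $P=H_i(f;N^\circ)$ is finite over $D_r^\circ$, and $\mu(P[1/p])$ is the multiplicity of $P/\varpi$ minus that of $P[\varpi]$. So the left side is the Euler characteristic of the Koszul complex of $N^\circ/\varpi$ over the generic points of the $V$. Over these points, filter $N^\circ/\varpi$ by quotients by prime ideals. Those of dimension less than $\delta$ contribute $0$, and the others give the right side.

\begin{lemma}\label{lem:disc}
Suppose that $\Sp A$ is finite over a closed polydisc of dimension $\delta$ and that $\dim N=\delta+e$. Then above every point of the polydisc there is a point where the fibre of $N$ has dimension $e$.
\end{lemma}
\begin{proof}
We may assume that $\Sp A$ is the unit polydisc, with coordinates $f$, and that the point is the origin. The right side of (\ref{eq:euler}) is positive, so some $H_i(f;N)$ has dimension $e$. By the Artin--Rees lemma for the central elements $f$, this module is a subquotient of a sum of copies of $N/(f)^jN$ for some $j$. Hence $N/(f)N$ has dimension $e$.
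\end{proof}

\begin{lemma}\label{lem:curve}
Suppose that $\Sp A$ is a smooth connected curve. If the fibre of $N$ has dimension $e$ at uncountably many points, then it has dimension $e$ at every point.
\end{lemma}
\begin{proof}
Fix a point $w$. After enlarging $L$ and passing to a connected component, we may assume that $w$ and infinitely many of the given points are $L$-rational. By the semistable reduction theorem \cite{BL}, we may also assume that $\Sp A$ has a regular semistable formal model, with smooth components and rational nodes. Rational points specialize to smooth points. Each component $\Gamma$ has a multiplicity $\mu_\Gamma=\mu_\Gamma(N)$, which can be computed on any affine open that meets it.

We claim that $\mu_\Gamma=\mu_{\Gamma'}$ when $\Gamma$ and $\Gamma'$ meet. Near a node, let $u,v$ be their equations, with $uv=\varpi$. Take $f=u+v^j$ with $j\ge1$, on an affine open on whose special fibre $f$ vanishes only at the node. The quotient by $f$ is $\cO[v]/(v^{j+1}+\varpi)$, the ring of integers of a totally ramified extension of degree $j+1$. So the left side of (\ref{eq:euler}) is divisible by $j+1$. The right side is $j\mu_\Gamma+\mu_{\Gamma'}$. Thus $j+1$ divides $\mu_\Gamma-\mu_{\Gamma'}$ for every $j$, which proves the claim. As the special fibre is connected, all $\mu_\Gamma$ have a common value $\mu_0$.

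At a rational point with local equation $f$, formula (\ref{eq:euler}) reads $\mu(N/fN)-\mu(N[f])=\mu_0$. Infinitely many of the given rational points have the same specialization. Since $N$ is Noetherian on an affine open containing it, $N[f]=0$ at all but finitely many of them. So $\mu_0>0$. The same formula at $w$ now gives $\mu(N/fN)>0$.
\end{proof}

\subsection{Automorphic components}
\begin{theorem}\label{thm:lift}
Let $Z$ be the union of the automorphic components of $\fX_\bk$. If $(x,z)\in Z$, then $\Pi(x)^{\an}[I_{\bk,z}]$ is non-zero of dimension $e$. Otherwise it is zero. Moreover $Z=Y_\bk$.
\end{theorem}
\begin{proof}
Let $\mathcal S$ be the set of $(x,z)$ with $\Pi(x)^{\an}[I_{\bk,z}]\neq0$. By (M3), generic classical points are dense in $Y_\bk$. Hence $\mathcal S\subset Y_\bk\subset Z$ by Theorem \ref{thm:nec}, and the ideal of $Z$ kills all $N_{A,r}$. Let $C$ be an automorphic component, and put $\delta=\dim C=q+s+e$. Let $C^\circ$ be the set of smooth points of $Z$ that lie on $C$. It is connected.

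\emph{Step 1.} Let $w\in\mathcal S$ be a point that lies on $C$ and on no other component of $Z$. Take a small closed polydisc $\Sp A$ around $w$. For $r$ large, $N_{A,r}\ne0$, so it has dimension $\delta+e$ by Proposition \ref{prop:pure}. It is a module on the affinoid $C\cap\Sp A$, which is finite over a polydisc of dimension $\delta$. By Proposition \ref{prop:ch} we can apply Lemma \ref{lem:disc}. Applied to a point outside the image of the singular locus, it shows that $\mathcal S$ meets $C^\circ$. If $w\in C^\circ$, we can choose $\Sp A$ so that $C\cap\Sp A$ is itself a polydisc. Then, for $r$ large, the fibre has dimension $e$ at every point of this neighbourhood of $w$ in $C$.

\emph{Step 2.} By definition $C$ contains a point $(y,z)$ with $y$ generic and classical. By Proposition \ref{prop:model}, it lies on no other component of $Z$. The ideal $I_{\bk,z}$ is proper and contains $\ker\chi_{h(z)}$, so it kills $V(h(z))$. Hence $(y,z)\in\mathcal S$. By Step 1 there is a point $w_0\in\mathcal S\cap C^\circ$.

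\emph{Step 3.} Let $w\in C$. Some connected affinoid curve in $C$ passes through $w$ and meets $C^\circ$. By \cite[Thm.~6.1.1]{dJ}, any two points of the connected space $C^\circ$ are joined by a chain of connected affinoid curves. After normalizing, we obtain points $w_0,\dots,w_{l-1}\in C^\circ$ and $w_l=w$, and smooth connected affinoid curves mapping to $C$, such that the image of the $i$-th curve contains $w_{i-1}$ and $w_i$.

Suppose that $w_{i-1}\in\mathcal S$, and take $r$ large. By Step 1, the fibre of $N$ has dimension $e$ at uncountably many points of the $i$-th curve. By Proposition \ref{prop:ch} and Lemma \ref{lem:curve}, it has dimension $e$ at $w_i$. By induction this holds at $w$. Together with (\ref{eq:upper}), this proves the theorem.
\end{proof}

\begin{corollary}\label{cor:cris}
Under the hypothesis of Proposition \ref{prop:cris}, crystalline classical points are Zariski dense in every automorphic component of $\fX_\bk$.
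\end{corollary}
\begin{proof}
They are dense in $Y_\bk=Z$, hence in each irreducible component of $Z$.
\end{proof}

\subsection{Primitive ideals}
Fix regular integral weights $h$. It remains to pass from the ideals $I_{\bk_T,0}$ to the primitive ideals $I_T$.

\begin{lemma}\label{lem:prim}
Let $\Pi$ be an admissible locally analytic representation of $H$. Let $J\supset\ker\chi_h$ be a two-sided ideal of $U$ with $\Pi[J]\ne0$. Then $\dim\Pi[J]=\dim\Pi[I_T]$ for some $I_T\supset J$.
\end{lemma}
\begin{proof}
Choose two-sided ideals $J=J_0\subset\dots\subset J_l=U$ whose successive quotients are simple bimodules. The left annihilator of $J_{i+1}/J_i$ is a prime ideal containing $J$, so it is some $I_T$. Choose a finite-dimensional $\Ad$-stable subspace $E\subset J_{i+1}$ that generates $J_{i+1}$ as a left ideal. The map $v\mapsto(u\mapsto uv)$ is a continuous equivariant injection
\[\Pi[J_i]/\Pi[J_{i+1}]\hookrightarrow E^*\otimes\Pi[I_T].\]
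Tensoring with $E^*$ does not change the dimension. Indeed, $H$ acts trivially modulo $p$ on a lattice in $E$, so the characteristic varieties at radius $r$ are the same. Hence $\dim\Pi[J]\le\dim\Pi[I_T]$ for one of these $T$. The opposite inequality is clear.
\end{proof}

\begin{proposition}\label{prop:attain}
Suppose that $(x,0)$ lies on an automorphic component of $\fX_{\bk_T}$ and that $T(x)=T$. Then $\Pi(x)^{\an}[I_T]$ is non-zero of dimension $e_T$.
\end{proposition}
\begin{proof}
We use descending induction on $T$. By Theorem \ref{thm:lift} and Lemma \ref{lem:prim}, there is an ideal $I_{T'}\supset I_{\bk_T,0}$ such that $\Pi(x)^{\an}[I_{T'}]$ is non-zero of dimension $e_T$. Theorem \ref{thm:nec} gives $T\le T'$.

Suppose that $T<T'$. Generic classical points of weights $h$ exist, by (M1) and (M3). So Lemma \ref{lem:strata} gives a point $(x',0)$ on an automorphic component of $\fX_{\bk_{T'}}$ with $T(x')=T'$. By induction $\Pi(x')^{\an}[I_{T'}]\ne0$, and hence $\Pi(x')^{\an}[I_{\bk_T,0}]\ne0$. Theorem \ref{thm:nec} then gives $T'\le T$, a contradiction. Thus $T'=T$.
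\end{proof}

\begin{theorem}\label{thm:class}
Let $y\in\fX$ be a generic classical point of weights $h$.
\begin{enumerate}
\item For every $T$, the representation $\Pi(y)^{\an}[I_T]$ has dimension $e_T$ and annihilator $I_T$.
\item For every $x$ of weights $h$ in some neighbourhood of $y$, the tableau $T(x)$ is the least $T$ with $\Pi(x)^{\an}[I_T]\neq0$, and $\Pi(x)^{\an}[I_{T(x)}]$ has dimension $e_{T(x)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (2) follows from Lemma \ref{lem:strata}, Proposition \ref{prop:attain} and Theorem \ref{thm:nec}.

For (1), let $\Sp A$ be the curve of Lemma \ref{lem:strata}, mapped to $\fX\times\{0\}$. Let $I\subset U[z]$ be the ideal generated by $I_T$ and the $z_b$. It contains $I_{\bk_T}$, so Proposition \ref{prop:ch} applies to $N^I_{A,r}$ for $r$ large. By Proposition \ref{prop:attain}, at all but finitely many points of the curve the fibre of $N^I_{A,r}$ has dimension $e_T$, once $r$ is large in terms of the point. There are only countably many radii, so one large $r$ works for uncountably many points. By Lemma \ref{lem:curve} and (\ref{eq:upper}), $\Pi(y)^{\an}[I_T]$ has dimension $e_T$.

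Suppose that its annihilator $J$ is strictly larger than $I_T$. Lemma \ref{lem:prim} and (\ref{eq:upper}) give $e_T\le e_{T'}$ for some $I_{T'}\supset J\supsetneq I_T$. This is impossible.
\end{proof}

Classical points of $\mathbb T$ are generic, so Theorem \ref{thm:B} follows. For the bound on the length stated after it, list the tableaux in order of increasing $e_T$. The prime ideal $I_T$ contains none of the earlier ideals, so it does not contain their intersection. By part (1), $\Pi(y)^{\an}[I_T]$ is therefore not contained in the closed sum of the earlier subrepresentations.

\end{document}
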